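# HARNACK'S INEQUALITY FOR DEGENERATE CONVEX EQUATIONS AND POTENTIAL THEORY IN CALIBRATED GEOMETRY

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

Let $F$ be a convex cone subequation on $\mathbf R^n$, with no symmetry or uniform ellipticity assumed. We determine when its solutions have interior regularity. Harnack's inequality for negative solutions, interior Hölder estimates, and the continuity of all maximal subsolutions are each equivalent to one geometric condition: none of the planes along which the equation degenerates is locally polar. The critical Hölder exponent is determined by the subsolutions which are constant along such planes.

The condition fails in complex geometry. It holds in special Lagrangian, associative, coassociative and Cayley geometry, where we find the optimal exponents and show that they are attained. Under the same condition the theorems of Josefson and Bedford–Taylor on polar sets hold. An example shows that both can fail without it.

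**TABLE OF CONTENTS**

1. Introduction.
2. Convex Subequations and Their Planes.
3. The Strict Regularization.
4. The Regularity Theorem.
5. The Sharp Exponent Theorem.
6. The Polar Set Theorem.

Appendix A. A Locally Polar Set Which Is Not Polar.

## 1. Introduction.

In [HL₅], [HL₆] Harvey and Lawson developed a theory of tangents to subsolutions of degenerate elliptic equations. These tangents are maximal away from the origin, but in general they are solutions only where they are continuous. The gap is real: a plurisubharmonic function which omits one variable is maximal, however singular it may be. This paper determines the convex equations for which the gap occurs.

Throughout, $F\subset{\rm Sym}^2(\mathbf R^n)$ is a nonempty closed set with the following properties.

(i) (Positivity) $F+\mathcal P\subset F$, where $\mathcal P=\{A\ge0\}$.

(ii) (Convexity) $F$ is a convex cone.

(iii) (Completeness) ${\rm tr}A\ge0$ for all $A\in F$.

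Property (iii) can be arranged by a linear change of coordinates whenever the equation involves all the variables. No invariance is assumed. Set
$$\mathcal A=\{a:\ {\rm tr}\,a=1,\ {\rm tr}(aA)\ge0\ \ \forall A\in F\},\qquad \mathbf f(A)=\min_{a\in\mathcal A}{\rm tr}(aA).\tag{1.1}$$
Then $\mathcal A\subset\mathcal P$ is compact and $F=\{\mathbf f\ge0\}$. The viscosity subsolutions of the Bellman equation $\mathbf f(D^2u)=0$ are called **$F$-subharmonic**; we exclude functions which are $\equiv-\infty$ on a component. The continuous real-valued solutions are called **$F$-harmonic**.

An $F$-subharmonic function $u$ is **$F$-maximal** if every $F$-subharmonic $v$ with $v\le u$ outside a compact set satisfies $v\le u$ everywhere. A set is **polar** if some $F$-subharmonic function on $\mathbf R^n$ is $-\infty$ on it. It is **locally polar** if this can be achieved near each of its points by a function defined there. We write $B_r=\{|x|<r\}$.

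**Definition 1.1.** An **$F$-plane** is the range of a matrix $a\in\mathcal A$. An $F$-subharmonic function is **cylindrical** if it is constant on each affine plane parallel to some fixed $F$-plane.

**Definition 1.2.** The **transverse exponent** $\alpha_F\in[0,1]$ is the supremum of those $\alpha\in(0,1)$ for which every cylindrical function $V$ on $\mathbf R^n$ with $V\le C(1+|x|^\alpha)$ is constant. If there are none, $\alpha_F=0$.

Our main result is the following.

**THE REGULARITY THEOREM.** *The following are equivalent.*

(a) *No $F$-plane is locally polar.*

(b) *$\alpha_F>0$.*

(c) *There is a constant $C$ with $\sup_{B_{1/2}}|u|\le C\inf_{B_{1/2}}|u|$ for every negative $F$-harmonic $u$ on $B_2$.*

(d) *The $F$-harmonic functions on $B_2$ with $|u|\le1$ are equicontinuous on $B_1$.*

(e) *Every $F$-maximal function is $F$-harmonic.*

*Moreover, if $0<\alpha<\alpha_F$, then every $F$-maximal function on $B_1$ satisfies*
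$$\|u\|_{C^{0,\alpha}(B_{1/2})}\le C(F,\alpha)\,\|u\|_{L^1(B_1)}.\tag{1.2}$$
*If $\alpha_F<\alpha<1$, some locally bounded $F$-maximal function is not locally of class $C^{0,\alpha}$.*

A compact set $\mathbf G\subset G(p,\mathbf R^n)$ of $p$-planes defines the subequation $F(\mathbf G)=\{A:{\rm tr}_WA\ge0\ \ \forall W\in\mathbf G\}$. Here $\mathcal A$ is the convex hull of the matrices $P_W/p$, where $P_W$ is orthogonal projection. So (a) says that *no plane of $\mathbf G$ is locally polar*. Complex lines are pluripolar, and this accounts for the failure of regularity in pluripotential theory. The other principal calibrations behave differently.

**THE SHARP EXPONENT THEOREM.** *For $F=F(\mathbf G)$ the transverse exponent is as follows.*

| $\mathbf G$ | $\alpha_F$ |
|---|---|
| special Lagrangian planes in $\mathbf C^m$, $m\ge3$ | $(m-2)/(m-1)$ |
| associative planes, or coassociative planes, in $\mathbf R^7$ | $1/2$ |
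| Cayley planes in $\mathbf R^8$ | $2/3$ |
| Lagrangian planes, isotropic $p$-planes, or all $p$-planes ($p<n$) | $1$ |

*In each case (1.2) holds with $\alpha=\alpha_F$, and ${\rm dist}(x,W)^{\alpha_F}$ is $F$-harmonic for every $W\in\mathbf G$.*

*In addition, $\alpha_F>0$ for every compact ${\rm SU}(m)$-invariant $\mathbf G$ in $\mathbf C^m$, $m\ge3$, which contains no complex subspace.*

The last result concerns Lelong's two problems. A set is **negligible** if it is contained in $\{u<u^*\}$, where $u$ is the supremum of a family of $F$-subharmonic functions which is locally bounded above, and $u^*$ is its upper semicontinuous regularization.

**THE POLAR SET THEOREM.** *Suppose $\alpha_F>0$.*

(a) *Every countable union of locally polar sets is polar.*

(b) *Every negligible set is polar.*

(c) *A Borel set is polar if all its compact subsets are polar.*

*On the other hand, there is a subequation on $\mathbf R^8$ satisfying (i)–(iii) for which (a) and (b) both fail.*

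**Earlier work.** If $F$ is uniformly elliptic, the only $F$-plane is $\mathbf R^n$, and Harnack's inequality is due to Krylov and Safonov [KS]. Estimates are known for various degenerate equations depending only on eigenvalues; see [T], [BGI], [FV]. Reduction to functions of fewer variables appears in the Liouville theorems of Dinew–Kołodziej [DK] and Székelyhidi [Sz].

The closest result known to us is that of Fang, Ma and Wu [FMW]. They use quotients by subspaces to characterize the convex subequations whose bounded, *uniformly Hölder continuous* entire solutions are constant. Definition 1.2 is a quantitative relative of their condition. They assume a Hölder bound, while our problem is to produce one.

Section 3 uses a regularization in the spirit of Kiselman's Legendre transform [K], and Section 5 uses the method of Ishii and Lions [IL]. The exponent $(p-2)/(p-1)$ is familiar from the work of Stein and Weiss [SW] on harmonic gradients.

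For plurisubharmonic functions, parts (a) and (b) of the Polar Set Theorem are due to Josefson [J] and Bedford–Taylor [BT]. For Hessian equations see [La], [KN]. The theory in [BT], [La], [KN] rests on Hessian measures, which are not available in the calibrated potential theories of [HL₂].

**Note 1.3.** The sign in Harnack's inequality matters, as the solutions ${\rm dist}(x,W)^{\alpha_F}$ show. We do not prove (1.2) at $\alpha=\alpha_F$ for general $F$. Nor do we decide which subequations with $\alpha_F=0$ satisfy the conclusions of the Polar Set Theorem.

## 2. Convex Subequations and Their Planes.

We use two standard facts.

First, $u$ is $F$-subharmonic if and only if it is classically subharmonic and $L_au\equiv{\rm tr}(aD^2u)\ge0$ as a distribution for every $a\in\mathcal A$ ([HL₄], [HL₅, §9]). The class is therefore closed under sums, maxima, mollification, regularized suprema, and decreasing or $L^1_{\rm loc}$ limits other than $-\infty$. The usual compactness theorem and the lemmas of Hartogs and Choquet apply to it.

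Second, the $F$-harmonic functions are exactly the continuous real-valued $F$-maximal functions ([HL₃], [HL₅, §8]).

**Lemma 2.1.** *An $F$-subharmonic function obeys the maximum principle on each affine plane parallel to an $F$-plane. Cylindrical functions on a ball or on $\mathbf R^n$ are $F$-maximal.*

**Proof.** On the range of $a$, the operator $L_a$ is the Laplacian of a Euclidean structure. The restriction of $u$ to a parallel plane is the decreasing limit of the restrictions of its mollifications, and these are $L_a$-subharmonic. This proves the first claim. For the second, apply the first to the comparison function $v$ on each plane where $u$ is constant. ∎

**Lemma 2.2.** *Let $O$ be an open subset of a ball $B'$, and let $\chi\le0$ be bounded and upper semicontinuous on $O$. Among the $F$-subharmonic functions $v\le0$ on $B'$ with $v\le\chi$ on $O$ there is a largest one. It is bounded, and it is $F$-maximal on $B'-\overline O$.*

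**Proof.** The regularized supremum $h$ belongs to the family, and $h\ge\inf\chi$. Suppose $v$ is $F$-subharmonic on $B'-\overline O$ and $v\le h$ off a compact subset. Then $\max(v,h)$, extended by $h$, is $\le0$ by the maximum principle. Hence it belongs to the family, and $v\le h$. ∎

**Lemma 2.3.** *If $\alpha_F=0$, there is a cylindrical function $U\le0$ on $B_2$ which equals $-\infty$ on the corresponding $F$-plane.*

**Proof.** For $j\ge2$ choose a nonconstant entire $V^j\le C_j(1+|x|^{1/j})$, cylindrical along the range of $a_j\in\mathcal A$. For integers $k\ge0$ put
$$m_j(k)=\max_{|x|\le2^k}V^j,\qquad d_j(k)=m_j(k+1)-m_j(k).$$
The $d_j(k)$ are nonnegative and not all zero, and $4^{-k/j}d_j(k)\to0$ as $k\to\infty$. Let $k_j$ maximize this last quantity, and replace $V^j$ by $(V^j(2^{k_j}x)-m_j(k_j))/d_j(k_j)$. Now
$$m_j(0)=0,\qquad m_j(1)=1,\qquad m_j(k)\le k\,4^{k/j}.$$

Along a subsequence, $a_j\to a$ and $V^j\to V$ in $L^1_{\rm loc}$. Since $a\nabla V=0$, the function $V$ is cylindrical along $W={\rm range}(a)$. We have $V(0)\le0$. Using Hartogs' lemma, the maxima $m(k)$ of $V$ satisfy $1\le m(k)\le k+1$ for $k\ge1$. Hence $m(k)/m(k+1)\to1$ along a subsequence.

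The functions $U_k(x)=V(2^kx)/m(k+1)-1$ are $\le0$ on $B_2$ and $\le-1$ on $W$. Along the subsequence $\max_{\overline B_1}U_k\to0$, so $U_k\to0$ in $L^1_{\rm loc}(B_2)$. Let $U$ be the sum of a sufficiently sparse further subsequence. ∎

## 3. The Strict Regularization.

Fix $0<\alpha<\alpha_F$. The aim of this section is to place above any bounded subsolution a second one which is very strict wherever the two differ.

Let $\gamma$ be the standard Gaussian density. For an entire $F$-subharmonic function $V$ which is bounded below and has at most quadratic growth, set
$$V_r(x)=\int V(x+ry)\gamma(y)\,dy,\qquad r\ge0.$$
Then $V_r\ge V_0=V$, and $V_r$ is smooth for $r>0$. The hypothesis on $\alpha$ enters only through the next lemma.

**Lemma 3.1.** *There is $c=c(F,\alpha)>0$ with the following property. Suppose $V$ is as above, $V(y)\le|y|^\alpha+c|y|^2$ on $\mathbf R^n$, and $V_1(z)\ge1$ at a point $z$ with $|z|\le1$. Then $\mathbf f(D^2V_1(z))\ge c$.*

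**Proof.** Otherwise there are functions $V^j\le|y|^\alpha+|y|^2/j$, points $z_j\to z$, and $a_j\to a$ in $\mathcal A$, such that $V^j_1(z_j)\ge1$ and
$$\int\gamma(y-z_j)\,d(L_{a_j}V^j)(y)={\rm tr}\big(a_jD^2V^j_1(z_j)\big)\le1/j.\tag{3.1}$$
The nonnegative functions $|y|^\alpha+|y|^2-V^j$ have bounded integrals against $\gamma(y-z_j)$. So a subsequence of $V^j$ converges, in $L^1_{\rm loc}$ and almost everywhere, to an $F$-subharmonic function $V\le|y|^\alpha$. Fatou's lemma gives $\int V(z+y)\gamma(y)\,dy\ge1$. Since $V(0)\le0$, the function $V$ is not constant.

The measures $L_{a_j}V^j$ are nonnegative and $\gamma>0$. Therefore (3.1) gives $L_aV=0$ on all of $\mathbf R^n$. On each plane parallel to the range of $a$, a compactly supported mollification of $V$ is thus $L_a$-harmonic. It is bounded above by $C(1+|y|^\alpha)$ with $\alpha<1$, so it is constant there by the one-sided Liouville theorem. Hence $V$ is cylindrical, contradicting $\alpha<\alpha_F$. ∎

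Now let $w$ be $F$-subharmonic on $B_2$ with $-1\le w\le0$. Replace $w$ by $\max(w,|x|^2-3)$ on $B_2$, and extend it by $|x|^2-3$. The result is entire and $F$-subharmonic, is unchanged on $B_{\sqrt2}$, and satisfies
$$-1\le w(x+y)\le2|y|^2\qquad\text{for }|x|\le1,\ y\in\mathbf R^n.\tag{3.2}$$
This extension is understood in the formulas for $w_r$ and $g$. For $Q\ge\max(2n+2,\,3/c)$ and $|x|\le1$ define
$$g(x)=\max\{\,w_r(x+rz)-Qr^\alpha:\ 0\le r\le1,\ |z|\le1\,\}.\tag{3.3}$$

**Proposition 3.2.**

(1) *$g$ is upper semicontinuous, and $w\le g\le0$.*

(2) *$w(y)\le g(x)+Q|y-x|^\alpha$ whenever $|y-x|\le1$.*

(3) *If $g(x)>w(x)$, there is a smooth $\psi\le g$ with $\psi(x)=g(x)$ and $\mathbf f(D^2\psi(x))\ge cQ$.*

**Proof.** By (3.2) and Fatou's lemma, the expression in (3.3) is jointly upper semicontinuous in $(x,r,z)$. It is at most $(2n+2)r^2-Qr^\alpha\le0$. This proves (1) and shows that the maximum is attained. For (2), take $r=|y-x|$ and use $w\le w_r$.

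In case (3) the maximum is attained at some $(r,z)$ with $r>0$. Put
$$V(y)=\frac{w(x+ry)-g(x)}{Qr^\alpha}.$$
Then $V_1(z)=1$. If $r|y|\le1$, then $V(y)\le|y|^\alpha$ by (2). If $r|y|\ge1$, then $V(y)\le3r^{2-\alpha}|y|^2/Q\le c|y|^2$ by (3.2). So Lemma 3.1 applies. The function $\psi=w_r(\,\cdot+rz)-Qr^\alpha$ has $D^2\psi(x)=Qr^{\alpha-2}D^2V_1(z)$, and (3) follows. ∎

**Lemma 3.3.** *Let $v$ be bounded and $F$-subharmonic on $B_1$. Let $0<t\le1$, and let $\rho$ be smooth with $D^2\rho\le tcQ\,I$. Put $h=(1-t)v+tg-\rho$. If $\{h>w\}\subset\{g>w\}$, then $\max(w,h)$ is $F$-subharmonic on $B_1$.*

**Proof.** Let $\varphi$ touch $\max(w,h)$ from above at $x$. If $h(x)\le w(x)$, then $\varphi$ is a test function for $w$. Otherwise take $\psi$ from Proposition 3.2(3). Then $\varphi-t\psi+\rho$ is a test function for $(1-t)v$ at $x$. Since $tD^2\psi(x)-D^2\rho(x)\in F$, we get $D^2\varphi(x)\in F+F\subset F$. ∎

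## 4. The Regularity Theorem.

**Proof of (1.2) for bounded functions.** Let $w$ be $F$-maximal on $B_2$ with $-1\le w\le0$. Fix $x_0\in B_{1/2}$, take $cQ>33$, and apply Lemma 3.3 with $t=1$ and $\rho=16|x-x_0|^2$. Where $|x-x_0|\ge1/4$ we have $g-\rho\le-1\le w$. Maximality gives $g-\rho\le w$ on $B_1$, so $g(x_0)=w(x_0)$. Proposition 3.2(2) then yields $w(y)-w(x_0)\le Q|y-x_0|^\alpha$. After rescaling, every bounded $F$-maximal function satisfies
$$[u]_{C^{0,\alpha}(B_{r/2}(x))}\le Qr^{-\alpha}\,{\rm osc}_{B_{2r}(x)}\,u.\tag{4.1}$$

Suppose $u$ is bounded and $F$-maximal on $B_1$. Put $d(x)=1-|x|$ and $S=\sup d^n|u|$. Apply (4.1) with $r=d(x)/4$, and compare $u(x)$ with its average over $B_{\delta r}(x)$, where $\delta\le1/2$. This gives
$$S\le C\delta^{-n}\|u\|_{L^1(B_1)}+2^{n+1}Q\delta^\alpha S.$$
For small $\delta$ the last term is absorbed. Together with (4.1) this proves (1.2). By exhaustion it holds for all locally bounded $F$-maximal functions.

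**Proof that (b) implies the other conditions.** Let $B\Subset B'$ be concentric balls, and let $u\le0$ be $F$-subharmonic on $B'$. Let $u_k$ be the envelope of Lemma 2.2 with $O=B'-\overline B$ and $\chi=\max(u,-k)$. The $u_k$ decrease, satisfy $u\le u_k\le0$, and are bounded and $F$-maximal on $B$. By the case just proved,
$$\text{the }u_k\text{ are locally bounded in }B,\text{ uniformly in }k.\tag{4.2}$$

If $u$ is $F$-maximal, then $\lim u_k=u$, because the two agree off $\overline B$. So $F$-maximal functions are locally bounded. This proves (1.2) in general, and with it (d) and (e).

If $u<0$ on $B_2$ and $x\in B_{1/2}$, the sub-mean value inequality on $B_{3/2}(x)$ gives $\|u\|_{L^1(B_1)}\le C|u(x)|$. So (1.2) implies (c).

Finally, suppose $u=-\infty$ on $W\cap B'$, where $W$ is an $F$-plane and the balls are centered at $0$. Then $u_k\le-k$ on $W\cap O$, so $u_k(0)\le-k$ by Lemma 2.1. This contradicts (4.2), and (a) follows.

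**Proof that each condition implies (b).** Suppose $\alpha_F=0$. Take $U$ from Lemma 2.3, dilated so that it is defined on $B_3$. It violates (a), and by Lemma 2.1 it violates (e).

The mollifications of $U-1$ are smooth and cylindrical, hence $F$-harmonic. They are bounded in $L^1(B_1)$, and their values at $0$ tend to $-\infty$. So (c) fails.

Sufficiently fine mollifications of $\max(U/k,-1)$ are $\le-1/2$ at $0$ and tend to $0$ in $L^1(B_1)$. So (d) fails.

**Proof of optimality.** Let $\alpha_F<\beta<\alpha<1$, and choose a nonconstant cylindrical $V\le C(1+|x|^\beta)$. Translate it and replace it by $\max(V-b,0)$ for a suitable constant $b$. We may then assume $V\ge0=V(0)$ and $V(x_1)>0$ for some $x_1$. The series
$$u(x)=\sum_{k\ge1}k^{-2}2^{-k\beta}V(2^kx)$$
converges locally uniformly to a cylindrical, hence $F$-maximal, function. Since $u(0)=0$ and $u(2^{-k}x_1)\ge k^{-2}2^{-k\beta}V(x_1)$, it is not of class $C^{0,\alpha}$. This completes the proof of the Regularity Theorem. ∎

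Bounded right-hand sides are also allowed.

**Corollary 4.1.** *Let $0<\alpha<\alpha_F$. Suppose $w$ is continuous and $F$-subharmonic on $B_2$, with $-1\le w\le0$ and $\mathbf f(D^2w)\le1$ in the viscosity sense. Then $[w]_{C^{0,\alpha}(B_{1/2})}\le C(F,\alpha)$.*

**Proof.** Take $Q$ and $\rho$ as at the start of this section. Suppose $g-\rho-w$ has a positive maximum at $x$. Up to a constant, the function $\psi-\rho$ then touches $w$ from below at $x$. Hence $cQ-32\le1$, a contradiction. So $g(x_0)=w(x_0)$, as before. ∎

## 5. The Sharp Exponent Theorem.

Let $F=F(\mathbf G)$, where $\mathbf G\subset G(p,\mathbf R^n)$, $p<n$, is invariant under a compact group $G\subset{\rm O}(n)$ acting transitively on the sphere. Averaging over $G$ shows that (iii) holds. Let $\mathfrak g$ be the Lie algebra of $G$, and write $\|T\|^2={\rm tr}\,T^tT$.

**Definition 5.1.** The set $\mathbf G$ has the **tilting property with constant $q$** if for each $W\in\mathbf G$ and each unit vector $e\perp W$ there is $\xi\in\mathfrak g$, bounded independently of $(W,e)$, such that $T=P_{W^\perp}\xi P_W$ satisfies
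$$|T^te|\ge1\qquad\text{and}\qquad\|T\|^2\le q.$$

**Proposition 5.2.** *Suppose $\mathbf G$ has the tilting property with constant $q<2$, and put $\alpha=2-q$. Then $\alpha_F\ge\alpha$, and both (1.2) and Corollary 4.1 hold with this exponent.*

**Proof.** Let $w$ be as in Corollary 4.1 and fix $x_0\in B_{1/2}$. Define $\omega$ on $[0,\frac14]$ by $\omega(0)=0$ and $\omega'(s)=s^{\alpha-1}(1-\sqrt s)$. We claim that, for large $Q$,
$$w(y)-w(x)-Q\omega(|y-x|)-16|x-x_0|^2\le0\qquad\text{when }|x-x_0|,\ |y-x|\le\tfrac14.\tag{5.1}$$

Otherwise a positive maximum occurs at an interior point with $y-x=se$, where $|e|=1$ and $s>0$. The Hessian of $Q\omega(|\cdot|)$ at $se$ is $Q\omega'(s)/s$ times
$$A=I-(q+\tau)\,ee^t,\qquad\tau=\frac{\sqrt s}{2(1-\sqrt s)}\in\Big[\frac{\sqrt s}2,\frac12\Big].$$
Apply the theorem on sums [CIL, Theorem 3.2] and divide by $Q\omega'(s)/s\ge Q/(2s)$. We obtain $X\in F$, a symmetric matrix $Y$, a plane $W\in\mathbf G$, and a matrix $A'$ with $\|A'-A\|\le\tau/(2q)$, such that
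$$\langle Xk,k\rangle-\langle Yh,h\rangle\le\langle A'(k-h),k-h\rangle\quad\forall h,k,\qquad{\rm tr}_WY\le M\equiv66\,p\,s/Q.\tag{5.2}$$
We may assume $M\le1$. Constants below depend only on $\mathbf G$.

Taking $h=0$ gives $X\le A'$. Since ${\rm tr}X\ge0$, it follows that $\|X\|\le C$. Next take $k=h+\lambda Xh$ with a small fixed $\lambda>0$. This gives $\langle Yh,h\rangle\ge\langle Xh,h\rangle+\lambda|Xh|^2$. Sum over an orthonormal basis of $W$ and use ${\rm tr}_WX\ge0$ to get
$${\rm tr}_WX\le M,\qquad\|XP_W\|\le C\sqrt M.\tag{5.3}$$

Write $e=e_W+\mu\hat e$ with $e_W\in W$, $\mu\ge0$, and $\hat e\perp W$ a unit vector. Take $\xi$ and $T$ from Definition 5.1 for $(W,\hat e)$. The function $\phi(t)={\rm tr}\big(\exp(t\xi)P_W\exp(-t\xi)X\big)$ is nonnegative, because $X\in F$ and $\mathbf G$ is invariant. Hence
$$0\le\phi(t)+\phi(-t)\le2M+t^2\phi''(0)+Ct^4.$$
Choosing $t=M^{1/4}$ gives $\phi''(0)\ge-C\sqrt M$. On the other hand, (5.3) gives
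$$\phi''(0)={\rm tr}\big((\xi^2P_W+P_W\xi^2+2\xi P_W\xi^t)X\big)=2\,{\rm tr}(T^tXT)+O(\sqrt M).$$

Set $S=\mu T+e_W(T^t\hat e)^t$. The second summand has range in $W$. Therefore
$${\rm tr}(S^tXS)=\mu^2\,{\rm tr}(T^tXT)+O(\sqrt M)\ge-C\sqrt M.$$
Also $S^te=T^t\hat e$ and $\|S\|^2\le\|T\|^2\le q$. Consequently
$${\rm tr}(S^tXS)\le{\rm tr}(S^tA'S)\le q-(q+\tau)+\tau/2=-\tau/2.$$
The two inequalities give $\sqrt s\le C\sqrt{s/Q}$, which is false for large $Q$. This proves (5.1). Taking $x=x_0$ gives the Hölder bound.

Now let $V$ be cylindrical with $V\le C(1+|x|^\beta)$, where $\beta<\alpha$. For any constant $b$, the mollifications of $\max(V,b)$ are $F$-harmonic and have oscillation $O(R^\beta)$ on $B_R$. The rescaled Hölder bound shows that they are constant. Hence $V$ is constant, and $\alpha_F\ge\alpha$. The Regularity Theorem now shows that $F$-maximal functions are $F$-harmonic, with interior supremum bounded by the $L^1$ norm. This gives (1.2). ∎

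**Some Examples.**

Give $\mathfrak{so}(n)$ the norm $|\xi|^2=\frac12\|\xi\|^2$, and put $e\wedge w=ew^t-we^t$. Then $\langle\xi,e\wedge w\rangle=\langle\xi w,e\rangle$.

For unit vectors $w\in W$ and $e\perp W$, let $\kappa$ be the squared length of the projection of $e\wedge w$ onto $\mathfrak g$. Let $\xi$ be this projection divided by $\kappa$. Then $\langle Tw,e\rangle=1$ and $\|T\|^2\le|\xi|^2=1/\kappa$. So we may take $q=1/\kappa$.

(a) The groups ${\rm G}_2$ and ${\rm Spin}_7$ act transitively on orthonormal pairs, so $\kappa$ is constant. Summing over an orthonormal basis gives $\kappa=\dim\mathfrak g/\dim\mathfrak{so}(n)$, which is $14/21$ and $21/28$ respectively. Thus $q=3/2$ for ${\rm G}_2$ and $q=4/3$ for ${\rm Spin}_7$.

(b) For ${\rm SU}(m)$, the projection of $e\wedge w$ onto $\mathfrak u(m)$ is $\frac12(e\wedge w+Je\wedge Jw)$, and $|J|^2=m$. Hence
$$\kappa=\tfrac12(1+\sigma^2)-\sigma^2/m,\qquad\sigma=\langle Je,w\rangle.$$
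If $W$ is special Lagrangian, take $w=Je$. Then $q=m/(m-1)$.

(c) Let $\mathbf G$ be ${\rm SU}(m)$-invariant, $m\ge3$, with no complex member. If $Je$ is not perpendicular to $W$, choose $w$ with $\sigma\ne0$; then $1/\kappa<2$. If $Je\perp W$, choose $w$ with $Jw\notin W$ and take $\xi=e\wedge w+Je\wedge Jw\in\mathfrak{su}(m)$. Then $T^te=w$ and $\|T\|^2=1+|P_WJw|^2<2$. Compactness gives a uniform $q<2$.

(d) For all $p$-planes take $\xi=e\wedge w$. For isotropic planes, including Lagrangian ones, write $e=\lambda Jw+e'$ with $w\in W$ a unit vector and $e'\perp W+JW$. Take $\xi=\lambda Jw\wedge w+e'\wedge w+Je'\wedge Jw\in\mathfrak u(m)$. In both cases $T=ew^t$, so $q=1$.

These examples give all the lower bounds in the Sharp Exponent Theorem. For the upper bounds we use the following lemma, a relative of the angle criterion [Lw].

**Lemma 5.3.** *Let $W$ and $W'$ be calibrated by the same $p$-form $\phi$, with principal angles $\theta_1\le\dots\le\theta_p$. Then $\sin\theta_p\le\sum_{i<p}\sin\theta_i$.*

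**Proof.** Choose orthonormal bases $e_i$ of $W$ and $e_i'=\cos\theta_i\,e_i+\sin\theta_i\,n_i$ of $W'$, with unit vectors $n_i\perp W$. Put
$$x_k=\phi(e_1',\dots,e_k',e_{k+1},\dots,e_{p-1},n_p).$$
Since $\phi$ is extremal at $W$, we have $\phi(e_1,\dots,e_{p-1},\cdot)=\pm\langle e_p,\cdot\rangle$ (cf. [HL₁]), and likewise at $W'$. So $x_0=0$ and $|x_{p-1}|=\sin\theta_p$. Since $\phi$ has comass one, $|x_k|\le|x_{k-1}|+\sin\theta_k$. ∎

By the Cauchy–Schwarz inequality,
$$\sum_i\sin^2\theta_i\ge\frac p{p-1}\sin^2\theta_p.$$
Let $p\ge3$ and $\alpha=(p-2)/(p-1)$, and put $V={\rm dist}(x,W)^\alpha$. Off $W$, the Hessian of $V$ is a positive multiple of $P_{W^\perp}-\frac p{p-1}ee^t$ for a unit vector $e\perp W$. Its trace on $W'$ is at least $\sum\sin^2\theta_i-\frac p{p-1}\sin^2\theta_p\ge0$. On $W$ the function $V$ has a minimum, so every test function there has nonnegative Hessian.

Thus $V$ is $F$-subharmonic. It is cylindrical and continuous, hence $F$-harmonic, and $\alpha_F\le\alpha$. This settles the special Lagrangian, associative and Cayley cases.

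Two coassociative planes have the same nonzero principal angles as their orthogonal complements, which are associative. So the same computation applies to them with $\alpha=1/2$. In the last line of the table, ${\rm dist}(x,W)$ is convex and cylindrical. The Sharp Exponent Theorem is proved. ∎

**Remark 5.4.** Let $M$ be a Gårding operator of degree $d$ with closed cone $F$ [HL₆, Appendix A]. Then $M(A)\ge M(I)\,\mathbf f(A)^d$ on $F$. So Corollary 4.1 applies, after normalization, to continuous admissible viscosity solutions of $M(D^2u)=f$ with $f\geq 0$ bounded. In particular, Proposition 5.2 gives an interior Lipschitz estimate for the Lagrangian Monge–Ampère equation, depending only on ${\rm osc}\,u$ and $\sup f$.

## 6. The Polar Set Theorem.

Fix $0<\alpha<\alpha_F$. For $E\subset B_{1/2}$, a **competitor** is an $F$-subharmonic function $v\le0$ on $B_2$ with $v\le-1$ on $E$. Let $h_E$ be the supremum of the competitors.

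If $v$ is a competitor for $E$, then $v/(1-\epsilon)$ is one for the open set $\{v<-1+\epsilon\}\cap B_{1/2}$. So $h_E$ is the supremum of the $h_O$ over open sets $O\supset E$. By Choquet's lemma there are decreasing open sets $O_j$, with $E\subset O_j\subset B_{1/2}$ and $O_j$ within distance $1/j$ of $E$, such that
$$v_j\equiv h_{O_j}\ \uparrow\ h_E^*\qquad\text{a.e., and locally uniformly on }B_2-\overline E.\tag{6.1}$$
The uniform convergence follows from Lemma 2.2 and (1.2). Each $v_j$ is a competitor, with $v_j\ge-1$ and $v_j=-1$ on $O_j$. Harnack's inequality passes to the limit $h_E^*$ on balls disjoint from $\overline E$.

**Lemma 6.1.** *Suppose each of countably many sets becomes, after translation and dilation, a set $E\subset B_{1/2}$ with $h_E^*\equiv0$. Then their union is polar.*

**Proof.** For one such $E$, (6.1) gives $\epsilon_j\to0$ with $v_j>-\epsilon_j$ on $\partial B_1$. Define
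$$\tilde v_j=\begin{cases}v_j&\text{on }B_1,\\ \max\big(v_j,\ \epsilon_j(|x|^2-2)\big)&\text{on }B_2-B_1,\\ \epsilon_j(|x|^2-2)&\text{outside }B_2.\end{cases}$$
This function is entire and $F$-subharmonic. It is $\le-1$ on $E$, is $\le\epsilon_j|x|^2$ everywhere, and tends to $0$ in $L^1_{\rm loc}$. Sum a rapidly convergent series of such functions, with infinitely many terms for each of the given sets. ∎

**Proof of (a).** If $u\le0$ on $B_2$ and $u=-\infty$ on $E$, then $\epsilon u$ is a competitor for every $\epsilon>0$. So $h_E^*\equiv0$. By the Lindelöf property, Lemma 6.1 applies to any countable union of locally polar sets. ∎

For (b) we need a way of cutting off a subsolution. This is the second use of Section 3.

**Lemma 6.2.** *Let $U\Subset U'\Subset B_1$ be open, and let $0<\epsilon<1$. There is $\delta>0$ with the following property. Suppose $-1\le w\le v\le0$ are $F$-subharmonic on $B_2$ and $\int_{U'-\overline U}(v-w)\le\delta$. Then there is an $F$-subharmonic function $\tilde w$ on $B_2$ with*
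$$w\le\tilde w\le v,\qquad\tilde w=w\ \text{ on }U,\qquad\tilde w\ge v-\epsilon\ \text{ off }U'.$$

**Proof.** Choose an open set $U''$ with $U\Subset U''\Subset U'$. Choose a smooth function $0\le\rho\le1$ which vanishes near $\partial U''$ and equals $1$ off a compact set $K\subset U'-\overline U$. Put $t=\epsilon/2$, take $Q$ so large that $D^2\rho\le tcQ\,I$, and form $g$ from $w$ by (3.3). Set
$$h=(1-t)v+tg-t-\rho.$$
Since $-1\le g,v\le0$, we have $h\le v$ on $B_1$, $h<w$ off $K$, and $h\ge v-\epsilon$ near $\partial U''$.

Suppose $x\in K$, $h(x)>w(x)$ and $g(x)=w(x)$. Then $v(x)-w(x)>t$. Extend $v$ in the same way as $w$, so that $0\le v-w\le1$ on $\mathbf R^n$. For $0<r\le1$, (3.3) gives
$$v(x)-w(x)\le v_r(x)-w_r(x)+Qr^\alpha\le Cr^{-n}\delta+\int_{|y|\ge d/r}\gamma\,dy+Qr^\alpha,$$
where $d$ is the distance from $K$ to the complement of $U'-\overline U$. Choosing first $r$ and then $\delta$ small makes the right side less than $t$, a contradiction.

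So Lemma 3.3 applies, and $w'=\max(w,h)$ is $F$-subharmonic on $B_1$. It extends to $B_2$ by $w$. Take $\tilde w=w'$ on $U''$ and $\tilde w=\max(w',v-\epsilon)$ elsewhere. ∎

**Proposition 6.3.** *There is $\eta>0$ such that if $E\subset B_{1/4}$ and $h_E^*\ge-\eta$ on $E$, then $h_E^*\equiv0$.*

**Proof.** Write $h=h_E^*$. By upper semicontinuity, $h\ge-\eta$ on $\overline E$.

Let $x\in B_{1/2}-\overline E$, and let $x'\in\overline E$ be a nearest point, at distance $d$. Harnack's inequality gives $|h|\ge|h(x)|/C$ on $B_{d/4}(x)$. The sub-mean value inequality on $B_{2d}(x')\subset B_2$ then gives $|h(x)|\le8^nC\eta$. Fixing $\eta$ small, we have
$$h\ge-\tfrac12\qquad\text{on }B_{1/2}.\tag{6.2}$$

Fix $i$, and put $O=O_i$ and $\phi=v_i$, so that $\phi=-1$ on $O$. We shall prove that $h\ge\frac34\phi$ almost everywhere. Letting $i\to\infty$ will give $h\ge\frac34h$, and hence $h\equiv0$.

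Exhaust $O$ by open sets $U_1\Subset U_2\Subset\cdots$. Let $\epsilon_k=2^{-k-2}$ and $s_k=\sum_{j<k}\epsilon_j$. Let $\delta_k$ be given by Lemma 6.2 for $(U_k,U_{k+1},\epsilon_k)$. Passing to a subsequence in (6.1), assume $\int_{B_1}(h-v_k)\le\delta_k$.

Starting with $w_1=v_1$, we construct $F$-subharmonic functions satisfying
$$-1\le w_k\le v_k,\qquad w_k\ge v_k-s_k\ \text{ off }U_k,\qquad w_{k+1}=w_k\ \text{ on }U_k.$$
Given $w_k$, apply Lemma 6.2 to $w=w_k$ and $v=\max(w_k,v_{k+1}-s_k)$. This is allowed because $v-w\le h-v_k$ off $U_k$. The resulting function is $w_{k+1}$.

The lemma applies equally to $w=w_k$ and $v=\max(w_k,h-s_k)$. It produces $\hat w_k$ with $-1\le\hat w_k\le0$, with $\hat w_k=w_k$ on $U_k$, and with $\hat w_k\ge h-\frac14$ off $U_{k+1}$. By (6.2), $\hat w_k\ge\frac34\phi$ on $O-U_{k+1}$. Hence
$$u_k=\begin{cases}\hat w_k&\text{on }O,\\ \max(\hat w_k,\tfrac34\phi)&\text{on }B_2-\overline U_{k+1}\end{cases}$$
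is well defined and $F$-subharmonic.

A subsequence of $u_k$ converges in $L^1_{\rm loc}$ to an $F$-subharmonic function $u\le0$. On each $U_k$ the sequence is eventually equal to $w_k$, so $u=w_k\le v_k$ there. Thus $u\le-1$ on $E$, and $u$ is a competitor. It follows that $h\ge u\ge\frac34\phi$ almost everywhere off $O$. On $O$ the inequality $h\ge\frac34\phi$ follows from (6.2). ∎

**Proof of (b).** Let $u=\sup u_\lambda$, and suppose $u(x)<u^*(x)$. Choose rational numbers $s,t,t'$ with
$$u(x)<s<t<u^*(x)<t',\qquad t'-t\le\eta(t'-s).$$
Choose a ball $B_{2r}(y)$, with rational center and radius, on which $u^*<t'$ and such that $x\in B_{r/4}(y)$. Then $\{u<u^*\}$ is covered by the countably many sets
$$E=\{u<s,\ u^*>t\}\cap B_{r/4}(y)$$
obtained in this way. After rescaling the ball to $B_2$, each function $(u_\lambda-t')/(t'-s)$ is a competitor for $E$. Hence $h_E^*\ge(u^*-t')/(t'-s)\ge-\eta$ on $E$. Apply Proposition 6.3 and Lemma 6.1. ∎

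**Proof of (c).** For $E\subset B_{1/2}$ put ${\rm cap}(E)=\int_{B_2}|h_E^*|$. This set function is monotone, and by Lemma 6.1 and the proof of (a) it vanishes exactly on polar sets. By (6.1) it is outer regular, hence continuous along decreasing sequences of compact sets.

Let $E_j\uparrow E$, and put $h=\lim h_{E_j}^*\ge h_E^*$. By (a) and (b), $h\le-1$ on $E$ outside a polar set $N$. Choose an $F$-subharmonic $\psi\le0$ on $B_2$ with $\psi=-\infty$ on $N$. Then $h+\epsilon\psi$ is a competitor for $E$ for every $\epsilon>0$, so $h=h_E^*$.

Thus cap is a Choquet capacity. Choquet's capacitability theorem and (a) give (c). ∎

## Appendix A. A Locally Polar Set Which Is Not Polar.

Here we prove the last assertion of the Polar Set Theorem. The idea is to use a curved submanifold along which the value $-\infty$ propagates, and which is locally polar in one region but not in another.

Let $S\cong\mathbf R^5$ be the space of traceless symmetric $3\times3$ matrices with the norm $\|\cdot\|$. Use coordinates $(x,y)\in\mathbf R^3\times S=\mathbf R^8$. Put
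$$\beta(v,w)=\tfrac12(vw^t+wv^t)-\tfrac13\langle v,w\rangle I,\qquad z=y-\tfrac12\beta(x,x),\qquad\Sigma=\{z=0\}.$$
For $\xi\in\mathbf R^3$ consider the constant coefficient operator
$$D_\xi=\sum_{i=1}^3\big(\partial_{x_i}+\beta(\xi,e_i)\cdot\partial_y\big)^2.$$
Let $F$ be the cone of Hessians on which all of the following operators are nonnegative:
$$\Delta,\qquad D_\xi\ \ (|\xi|\le2),\qquad D_0+\tfrac13\partial_\ell^2\ \ (\ell\in S,\ \|\ell\|=1).$$
It satisfies (i)–(iii).

Since $\sum\beta(e_i,e_i)=0$, a function $\Phi$ of $z$ alone satisfies
$$D_\xi\Phi={\rm tr}(b_{\xi-x}\Phi''),\qquad b_v=\sum_i\beta(v,e_i)\otimes\beta(v,e_i).\tag{A.1}$$
The nonzero eigenvalues of $b_v$ are $\frac23|v|^2$, $\frac12|v|^2$, $\frac12|v|^2$.

Fix $p_0=(x_0,y_0)\in\Sigma$ with $|x_0|=3/2$, and let $E=\Sigma\cap\overline B_{1/8}(p_0)$.

**The set $E$ is locally polar.** For $\Phi=\log\|z\|$, (A.1) gives $D_\xi\Phi\ge\frac13|\xi-x|^2/\|z\|^2$. Also $\partial_\ell^2\Phi\ge-1/\|z\|^2$, and $\Delta\Phi=D_0\Phi+3/\|z\|^2$. So $\Phi$ is $F$-subharmonic on $\{|x|>1\}$, and it equals $-\infty$ on $E$.

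**The set $E$ is negligible.** Let $\phi$ be the squared distance to $p_0$. Define $u_\epsilon=\max(\phi,\frac1{32}+\epsilon\Phi)$ on $B_{1/4}(p_0)$, and $u_\epsilon=\phi$ elsewhere. Since $\Phi<0$ on this ball, the $u_\epsilon$ are entire $F$-subharmonic functions, locally bounded above uniformly in $\epsilon>0$. On $E$ their supremum is at most $\frac1{64}$, while its regularization is at least $\frac1{32}$.

**The set $E$ is not polar.** Suppose $u$ is $F$-subharmonic on $\mathbf R^8$ and $u=-\infty$ on $E$. For a smooth function, the Laplacian of its restriction to $\Sigma$, in the coordinates $x$, is given by $D_\xi$ with $\xi=x$. By mollification, the restriction of $u$ to $\Sigma\cap\{|x|<2\}$ is subharmonic or $\equiv-\infty$. It is $-\infty$ on an open set, so it is $\equiv-\infty$.

Now let $\Psi=\|z\|^{1/2}+|x|^2$. At a point off $\Sigma$, take $\ell=z/\|z\|$. Then (A.1) gives
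$$\big(D_0+\tfrac13\partial_\ell^2\big)\Psi\le\big(\tfrac56|x|^2-\tfrac1{12}\big)\|z\|^{-3/2}+6.$$
This is negative on $\{\Psi<\delta\}-\Sigma$ for small $\delta$. So for $k>0$ the function $u-k\Psi$ has no finite local maximum there. Since $u=-\infty$ on $\Sigma$, we conclude that
$$u\le\max_{\{\Psi=\delta\}}u+k(\Psi-\delta)\qquad\text{on }\{\Psi<\delta\}.$$
Letting $k\to\infty$ gives $u=-\infty$ on an open set, which is impossible. ∎
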